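# Borel Summation of the Soft-Edge Expansions of the Gaussian β-Ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bornemann found that the finite-size corrections to the Tracy–Widom laws are linear forms in the derivatives of the limit law, with polynomial coefficients. We show that for the Gaussian ensembles the resulting series determines the finite-$n$ distributions exactly. For every $\beta>0$, the series for the $(k+1)$-th largest level is Borel summable, and its sum is the distribution of that level in every dimension $n>k+1/\beta$. Truncation after a number of terms proportional to $n$ leaves an exponentially small error. The proof represents the densities by a heat equation on $\mathbb R^4$, in which the dimension $n$ is a parameter that can be made complex.

*2020 Mathematics Subject Classification:* 60B20; 41A60; 40G10; 35K10; 17B68

## 1 Introduction

### 1.1 Level distributions and their expansions

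Let $x_{(1)}<\dots<x_{(n)}$ be the levels of the Gaussian $\beta$-ensemble, with joint density proportional to
$$\prod_{i<l}|x_i-x_l|^\beta\prod_i e^{-\beta x_i^2/4},\qquad \beta>0 .$$
We study the distribution functions $E_{n,k}(x)=\mathbb P(x_{(n-k)}\le x)$, $0\le k<n$. With $E_{n,-1}=0$ and $E_{n,n}=1$, they make up the gap-probability generating function:
$$\mathbb E\,(1-\xi)^{\#\{i\,:\,x_i>x\}}=\sum_{k=0}^n(1-\xi)^k\bigl(E_{n,k}(x)-E_{n,k-1}(x)\bigr).$$
The soft-edge variables are
$$x=2\sqrt\nu+\nu^{-1/6}s,\qquad h=\tfrac14\nu^{-2/3},\tag{1.1}$$
where in dimension $n$ we take $\nu=n':=n+\frac12-\frac1\beta$. As $n\to\infty$, $E_{n,k}(x)$ converges to a limit law $F_k(s)$, and $F_0$ is the $\beta$-Tracy–Widom distribution [23].

In [6, 7, 8], Bornemann arrived at expansions of the form
$$E_{n,k}(x)\sim\sum_{j\ge0}G_{k,j}(s)\,h^j,\qquad G_{k,0}=F_k,\qquad G_{k,j}=\sum_{i=1}^{2j}P_{j,i}(s)\,F_k^{(i)}(s)\quad(j\ge1),\tag{1.2}$$
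with polynomials $P_{j,i}$ that do not depend on $k$. He proved them through order $10$ for $\beta=2$ and derived them from two hypotheses for $\beta=1,4$. His simulations show high accuracy already at $n=10$. This raises the question of how much of the finite-$n$ law the series contains.

### 1.2 Summation of the expansion

We show that it contains all of it. In Section 3 we define the $P_{j,i}$, for all $j$ and all $\beta>0$, by finite linear algebra. With these, form the Borel transform of (1.2),
$$B_k(s;y)=\sum_{j=0}^\infty\frac{G_{k,j}(s)}{4^j\,\Gamma(1+2j/3)}\,y^{2j/3}.\tag{1.3}$$
Our main result, Theorem 6.1, states that (1.3) converges for small $y>0$, that it continues analytically along the positive axis, and that
$$\boxed{\;E_{n,k}\bigl(2\sqrt{n'}+n'^{-1/6}s\bigr)=n'\int_0^\infty e^{-n'y}B_k(s;y)\,dy\;}\tag{1.4}$$
**for all $\beta>0$, $k\ge0$, $s\in\mathbb R$ and all integers $n>k+1/\beta$.** Moreover, for $s$ bounded from below,
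$$\Bigl|E_{n,k}(x)-\sum_{j<m}G_{k,j}(s)h^j\Bigr|\le C^{m+1}\,\Gamma(1+2m/3)\,h^m,\tag{1.5}$$
with a constant $C$ independent of both $m$ and $n$.

### 1.3 Consequences and scope

- **(A)** The limit law $F_k$ determines the finite-$n$ laws by one linear procedure, the same for all $k$. For $\beta>1$ this recovers the whole generating function in every dimension. For example, the series for the GUE Tracy–Widom law sums at $n=1$ to the normal distribution. For $\beta=1$ and $n\ge2$ only the smallest level is left out, and it is the reflection of the largest.
- **(B)** Taking $m=\lfloor cn\rfloor$ in (1.5), with $c>0$ small, gives an error $O(e^{-c'n})$.
- **(C)** For the Gaussian ensembles and all quantities linearly induced at $\xi=1$, the expansions of [8] hold without the bound $m_*$ on the order and without Hypotheses I and II. The duality between $\beta=1$ and $\beta=4$ extends to $\beta\leftrightarrow4/\beta$; see (3.2).

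We do not treat the Laguerre ensembles, and our estimates are not uniform in $k$. We expect the series (1.2) to diverge, but we do not prove this.

The proof has four parts. Section 2 derives the heat equation. Section 3 solves it formally by means of the Virasoro algebra. Section 4 solves it for complex $h$ in a sector wide enough for Borel summation, by letting time run along a complex path. Section 5 passes from large $|\nu|$ to the half-plane $\operatorname{Re}\nu>k+\frac12$.

### 1.4 Related work

The rate $n^{-2/3}$ for $\beta=1,2$ is in Johnstone and Ma [17], and the first correction for $\beta=2$ is in Choup [9]. Further unitary ensembles are treated in [2, 20]. For the level density at even $\beta$, the shift $n'$ goes back to Forrester and Trinh [14]. Forrester, Rahman and Shen [13] found features of Bornemann's expansions at $\beta=6$ and suggested that they persist for general $\beta$. These works concern expansions to a fixed order. We know of no earlier result on the summability of (1.2), even for $\beta=2$.

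Several of our tools are adapted from elsewhere. Nonstationary Schrödinger equations for $\beta$-ensembles appear in Bloemendal and Virág [5], Nagoya [21] and Rumanov [24]. They are instances of the equations of Belavin, Polyakov and Zamolodchikov [4]. Virasoro constraints for gap probabilities were used by Adler and van Moerbeke [1]. Section 3 follows the construction of irregular vectors by Gaiotto and Teschner [15] (see also [22]), with a filtration of the kind used by Kostant [18].

The model for (1.4) is the theorem of Graffi, Grecchi and Simon [16] on the anharmonic oscillator. Lemma B.1 is a variant of the Ramis–Sibuya principle [3].

## 2 A heat equation for the densities

### 2.1 The equation

Put $\theta=\beta/2$ and $\mathcal H=L^2((0,\infty),t\,dt)$. Through $t=|\mathbf y|^2/4$, this is the space of radial functions on $\mathbb R^4$, and $\Delta=t\partial_t^2+2\partial_t$ is the Laplacian. Consider
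$$\partial_x\psi=\mathsf A_\nu(x)\psi,\qquad \mathsf A_\nu(x)=\theta\Bigl(\Delta-t\bigl(\tfrac14(x+t)^2-\nu\bigr)\Bigr).\tag{2.1}$$
The standard facts (P1)–(P3) that we use about such equations are listed in Appendix A.

For $0\le j<n$ and $y\in\mathbb R^{n-1}$ let
$$P=\prod_i\Bigl(1+\frac t{y_i}\Bigr),\qquad w=\prod_{i<l}|y_i-y_l|^\beta\prod_i|y_i|^\beta e^{-\theta(x-y_i)^2/2},$$
$$\psi_{n,j}(x,t)=e^{-(x+t)^2/4-(\beta-1)x^2/4}\int_{(-\infty,0)^j\times(0,\infty)^{n-1-j}}P\,w\,dy.\tag{2.2}$$
Let $Z_n$ be the normalization integral of the ensemble over $\mathbb R^n$.

**Lemma 2.1.** *The function $\psi_{n,j}$ solves (2.1) with $\nu=n'$, and*
$$\psi_{n,j}(x,0)=\frac{j!\,(n-1-j)!}{n!}\,Z_n\,E_{n,j}'(x).$$

*Proof.* The value at $t=0$ is read off by substituting $x_i=x-y_i$. The product $y_iP/(t+y_i)$ does not depend on $y_i$. Symmetrizing the terms that come from the Vandermonde factor, we get
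$$\sum_i\partial_{y_i}\Bigl(\frac{y_i}{t+y_i}Pw\Bigr)=\theta\bigl(tP_{tt}+2P_t-t(x+t)P_t+(n-1)tP\bigr)w-P\,\partial_xw .$$
The left side integrates to zero, since $w$ vanishes at $y_i=0$. Inserting the exponential factor of (2.2) gives (2.1). ∎

Under (1.1) and $t\mapsto\nu^{-1/6}t$, equation (2.1) becomes
$$\partial_s\psi=\mathsf L_h(s)\psi,\qquad \mathsf L_h(s)=\theta\bigl(\Delta-t\,Q_h(s+t)\bigr),\qquad Q_h(z)=z+hz^2.\tag{2.3}$$

### 2.2 Exterior powers

The solution belonging to the $(k+1)$-th largest level is singled out by conditions at both ends of the time axis. We impose them in exterior powers $\bigwedge^p\mathcal H$, viewed as spaces of antisymmetric functions. The pairing $(\cdot,\cdot)$ and the transpose are bilinear, and $\langle\cdot,\cdot\rangle$ is the inner product.

Let $U(r',r)$, $r\le r'$, be the propagator of a heat equation. A *forward solution* satisfies $\Omega(r')=U^{\otimes p}\Omega(r)$. A *backward solution* satisfies $\Omega(r)=(U^{\mathsf T})^{\otimes p}\Omega(r')$.

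If $\Omega^-$ is a forward solution with $p=k+1$ and $\Omega^+$ is a backward solution with $p=k$, then their contraction
$$\iota(\Omega^+,\Omega^-)(r,t)=\int\Omega^-(r;t,t_1,\dots,t_k)\,\Omega^+(r;t_1,\dots,t_k)\prod_i t_i\,dt_i\tag{2.4}$$
solves the original equation. For $k=0$ we always take $\Omega^+=1$.

## 3 The multilinear form

### 3.1 The polynomial coefficients

Consider the Virasoro algebra
$$[L_i,L_j]=(i-j)L_{i+j}+\frac{\mathsf c}{12}(i^3-i)\delta_{i+j,0},\qquad \mathsf c=13-6(\theta+\theta^{-1}).$$
Let $\mathcal M$ be the right module induced from a vector $a_0$ with $a_0L_{-m}=\theta\delta_{m,3}\,a_0$ for $m\ge2$. By the Poincaré–Birkhoff–Witt theorem, $\mathcal M$ is freely generated by $a_0$ over the enveloping algebra of $\mathfrak b=\operatorname{span}(L_j:j\ge-1)$.

Let $\epsilon(a)$ be the coefficient of $a_0$ in the monomial basis. Give $L_j$ the degree $j+3$, and let $\mathcal M_D$ be spanned by the monomials of degree at most $D$.

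**Lemma 3.1.** *There are unique $a_j\in\mathcal M_{4j}$, $j\ge1$, with $\epsilon(a_j)=0$ such that $a=\sum_{j\ge0}h^ja_j$ satisfies*
$$aL_{-m}=\theta(\delta_{m,3}+h\,\delta_{m,4})\,a,\qquad m\ge2 .$$

*Proof.* The elements $Y_m=L_{-m}-\theta\delta_{m,3}$, $m\ge2$, obey the same relations as the $L_{-m}$. They generate an enveloping algebra $\mathcal Y$, graded by $\deg Y_m=m$.

Write $X_i=L_{i-3}$ and commute $Y_m$ to the left through a monomial. By induction, $\mathcal M_DY_m\subset\mathcal M_{D-m}$. On the associated graded space $\mathbb C[X_2,X_3,\dots]$, the element $Y_m$ acts as the derivation $X_i\mapsto(i+m-3)X_{i-m}$. Here $X_0=\theta$, and $X_i=0$ for $i=1$ and for $i<0$.

If $X_m$ is the variable of largest index in a polynomial, then $Y_m$ acts on it as $(2m-3)\theta\,\partial/\partial X_m$. Hence every nonzero element of $\mathcal M$ is mapped to a nonzero multiple of $a_0$ by some element of $\mathcal Y$. The map
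$$\mathcal M_D\to(\mathcal Y_{\le D})^*,\qquad a\mapsto\bigl(u\mapsto\epsilon(au)\bigr),\tag{3.1}$$
is therefore injective. Both dimensions count the partitions of integers at most $D$ into parts at least $2$, so the map is bijective. Also, $\mathcal M_D$ is annihilated by the homogeneous elements of $\mathcal Y$ of degree above $D$.

The commutators of the $Y_m$ involve only indices $m\ge5$. So $Y_m\mapsto\theta\delta_{m,4}$ defines a character of $\mathcal Y$. The required identities $a_jY_m=\theta\delta_{m,4}a_{j-1}$ and $\epsilon(a_j)=0$ say precisely that $a_j$ corresponds under (3.1) to the part of this character of degree $4j$. ∎

Let $\mathfrak b$ act from the right on functions of $s$ by $F\cdot L_j=s^{j+1}F'$. Write $a_j=a_0u_j$ with $u_j$ in the enveloping algebra of $\mathfrak b$. We define $D_0=1$ and
$$D_jF=F\cdot u_j=\sum_{i=1}^{2j}P_{j,i}(s)F^{(i)}(s),\qquad j\ge1 .$$
The order is at most $2j$ because each generator has degree at least $2$.

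**Remark 3.2.** One checks that $u_1=\frac15L_1-\frac3{10\theta}L_{-1}^2$, so that
$$D_1=\frac{s^2}5\,\partial_s-\frac3{5\beta}\,\partial_s^2 .$$
This agrees with Tables 1 and 2 of [8]. For $\beta=4$, the variables used there are $2^{2/3}s$ and $2^{-2/3}h$.

In terms of $\theta^{j/3}L_j$ and $\theta^{-1/3}h$, the construction depends only on $\mathsf c$. The matrix of (3.1) is then block triangular over $\mathbb Q[\mathsf c]$ with rational diagonal blocks. Thus
$$P_{j,i}(s)=\theta^{-(i+j)/3}\,p_{j,i}(\theta^{1/3}s,\mathsf c),\qquad p_{j,i}\in\mathbb Q[s,\mathsf c],\tag{3.2}$$
and $\mathsf c$ is invariant under $\beta\mapsto4/\beta$.

### 3.2 A formal intertwiner

Let $\mathcal A$ be the algebra generated by $t$, $t\partial_t$ and $\Delta$. It consists of polynomial differential operators on $\mathbb R^4$ and is closed under transposition.

**Lemma 3.3.** *There is a formal series $\mathcal U=1+\sum_{j\ge1}h^j\mathcal U_j$, with $\mathcal U_j\in\mathcal A[s]$, such that $\partial_s\mathcal U=\mathsf L_h\mathcal U-\mathcal U\mathsf L_0$. If $\psi$ is a smooth solution of (2.3) for $h=0$ and $F'(s)=\psi(s,0)$, then $(\mathcal U_j\psi)(s,0)=(D_jF)'(s)$.*

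*Proof.* Put $z=s+t$, $\gamma=1/\beta$, $\gamma_s=(1-\gamma)/2$, $\gamma_z=(3\gamma-1)/2$ and $\Phi(s,z)=t^{1-\gamma}\psi$. Then (2.3) reads
$$\mathcal D\Phi=\theta Q_h(z)\Phi,\qquad \mathcal D=\theta\partial_z^2+\frac1{s-z}\partial_s-\frac{\gamma_s}{(s-z)^2}.$$
For a polynomial $f$ let $\mathcal L_f=f(z)\partial_z+\gamma_zf'(z)+f(s)\partial_s+\gamma_sf'(s)$. We have
$$[\mathcal D,\mathcal L_f]=2f'(z)\mathcal D+\mathcal L_g+\frac{\mathsf c}{12}f'''(z),\qquad g(w)=\frac{f'(w)-2f'(z)}{w-z}+\frac{f(w)-f(z)}{(w-z)^2},\tag{3.3}$$
where $z$ is a parameter in $g$. The terms acting on $s$ follow from the bracket of vector fields. For the other terms, use
$$g(z)=\tfrac32f''(z),\qquad g'(z)=\tfrac23f'''(z),\qquad \theta(1+2\gamma_z)=\tfrac32,\qquad \mathsf c=12\gamma_z(\theta-\tfrac23).$$
Write $\mathcal L_j=\mathcal L_f$ for $f=w^{j+1}$. In this case $\mathcal L_g=\sum_{m=2}^{j+1}(j+m)z^{m-2}\mathcal L_{j-m}$.

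Given a solution $\Phi$ for $h=0$, define $\Phi_b$ linearly in $b\in\mathcal M$ by $\Phi_{a_0}=\Phi$ and $\Phi_{bL_j}=\mathcal L_j\Phi_b$ for $j\ge-1$. Let $T(z)=\sum_{m\ge2}z^{m-2}L_{-m}$, which acts on each $b$ as a finite sum. For $f=w^{j+1}$, the Virasoro relations give
$$[L_j,T(z)]=f(z)T'(z)+2f'(z)T(z)+\sum_{m=2}^{j+1}(j+m)z^{m-2}L_{j-m}+\frac{\mathsf c}{12}f'''(z).$$
Comparison with (3.3) shows that the identity $\mathcal D\Phi_b=\Phi_{bT(z)}$ passes from $b$ to $bL_j$. It holds for $a_0$, hence for all $b$. By Lemma 3.1, $\mathcal D\Phi_a=\theta Q_h\Phi_a$.

In terms of $\psi(s,t)$, the operator $\mathcal L_f$ is
$$f(s)\partial_s+\frac{f(s+t)-f(s)}t\,(t\partial_t+1-\gamma)+\gamma_zf'(s+t)+\gamma_sf'(s).$$
At $t=0$ it maps $F'$ to $(fF')'$. Eliminating $\partial_s$ by means of the equation for $h=0$ turns $\Phi\mapsto\Phi_a$ into the required series $\mathcal U$.

The computation applies to formal power series solutions at any point with $t>0$. Their $t$-jets are arbitrary, so the intertwining relation is an identity of operators. ∎

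## 4 Gevrey expansion in a sector

Fix $k\ge0$ and $s_0\ge1$. In this section, constants depend only on $\beta$, $k$ and $s_0$. Let
$$\Sigma=\{h:\ 0<|h|<h_0,\ |\arg h|<\pi/3+\delta\},$$
with $\delta,h_0>0$ small. In the variable $\nu$, this sector is wider than a half-plane.

### 4.1 A complex time path

For $r\in\mathbb R$ put
$$\ell=\max(-r/2,0),\qquad R=\sqrt{1+4h^2\ell^2},\qquad \zeta=R+hr,\qquad q=t(t+r)+\ell^2 .$$
Thus $q=(t-\ell)^2$ for $r\le0$. Choose a smooth function $\chi$ that equals $1$ for $r\le-s_0-1$ and $0$ for $r\ge-s_0$. Our path is
$$s_h(r)=r+\chi(r)\frac{R-1}{2h},\qquad d=\partial_rs_h .$$
It is chosen so that, far to the left, the potential has a critical point at the *real* value $t=\ell$. Indeed, comparing coefficients of $t$ gives
$$t\,Q_h(s_h+t)=-\zeta\ell^2+qW+b,\qquad W=\zeta+ht .$$
Here $b=0$ unless $-s_0-1<r<0$. In that range, $b$ is a quadratic polynomial in $t$ with coefficients $O(h)$.

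Write $\psi(s_h(r),t)=e^{S(r)}v(r,t)$ with $S(r)=\theta\int_0^r d\,\zeta\,\ell^2$. Then (2.3) becomes
$$\partial_rv=-H(r)v,\qquad H=\theta d\,(-\Delta+qW+b).\tag{4.1}$$
For complex $h$ we take (4.1) as the definition of the problem.

**Lemma 4.1.** *If $\delta$ and $h_0$ are small, then for $h\in\Sigma$ and all $r$ we have $|d|\asymp1$, and the numbers $d$, $d\zeta$, $dh$ lie in a fixed sector $|\arg(\cdot)|\le\pi/2-c$.*

*Proof.* This is clear for $r\ge-s_0-1$. Otherwise put $w=2h\ell$ and $\tau=w/R$. Then $d=1-\tau/2$ and $\zeta=1/(R+w)$.

Suppose first that $0\le\arg w\le\pi/3$. Then $\tau$ is bounded, $\operatorname{Im}\tau\ge0$ and $-\pi/3\le\arg\zeta\le0$. On the ray $\arg w=\pi/3$, let $\varphi=\arg(e^{2\pi i/3}+|w|^{-2})$. There we have
$$\bigl(\operatorname{Re}(e^{-i\pi/3}\tau)\bigr)^2=\bigl(\operatorname{Re}\,(e^{2\pi i/3}+|w|^{-2})^{-1/2}\bigr)^2=\frac{\sin\varphi\,(1+\cos\varphi)}{\sqrt3}\le\frac34 .$$
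On the real ray, $\operatorname{Re}(e^{-i\pi/3}\tau)\le\frac12$. By the maximum principle, $\operatorname{Re}(e^{-i\pi/3}d)\ge\frac12-\frac{\sqrt3}4>0$ between the two rays. Hence $-\pi/6+c\le\arg d\le0$, and the claim follows in this range.

The functions $w\partial_w\tau$ and $w\partial_w\log\zeta=-\tau$ are bounded for $|\arg w|\le5\pi/12$. So the claim persists up to $\arg w=\pi/3+\delta$. Complex conjugation covers negative arguments. ∎

### 4.2 Cut-off problems and distinguished solutions

We call (4.1), with $h\in\Sigma$, *problem $\infty$*. For an integer $N\ge N_0$, *problem $N$* is obtained by two changes:

- in $d$ and $\zeta$, replace $r$ by the nearest point of $[-N,N]$;
- in $W$, replace $ht$ by $h\min(t,N)$.

Problem $N$ is considered in the full disc $|h|<\varepsilon/N$. Here $\varepsilon$ is so small that $d$ and $W$ stay close to $1$. We take $N_0$ large.

In all these problems, $d$ and $dW$ lie in a fixed sector $|\arg(\cdot)|\le\pi/2-c$, and
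$$\operatorname{Re}\langle Hv,v\rangle\ge c\bigl(\|\nabla v\|^2+\langle q|W|v,v\rangle\bigr).\tag{4.2}$$
The term $b$ is absorbed because $|b|\le C|h|(1+q)$ and $-\Delta+q\ge c$ for the times at which $b\neq0$. In particular, the propagators are contractions.

Put $\mu=W(r,\ell)$. For $|r|\ge s_0+1$, the explicit formulas give
$$|r\partial_rd|\le C,\qquad |r\partial_rW|+|t\partial_tW|\le C|W|,\qquad c\le|\mu|\le C(1+|hr|),\tag{4.3}$$
$$|W|\ge c|\mu|\ \text{ if }t\ge\ell/2;\qquad |W|\ge c|\zeta|\asymp|\mu|^{-1}\ \text{ if }r<0.\tag{4.4}$$
Let $\rho=\ell$ for $r\le0$ and $\rho=r$ for $r\ge0$. With principal square roots, define
$$\omega=\sqrt{\rho|\mu|},\qquad\lambda=\theta\sqrt\rho\,\sqrt d\,\sqrt{d\mu},\qquad\Theta(r)=\Bigl|\int_0^r\operatorname{Re}\lambda\Bigr| .$$
Then $\operatorname{Re}\lambda\asymp\omega$. Finally, let $e_-=(k+1)^2$ and $e_+=k(k+1)$.

**Lemma 4.2.** *Each problem has a nonzero forward solution $\Omega^-$ in $\bigwedge^{k+1}\mathcal H$ and a nonzero backward solution $\Omega^+$ in $\bigwedge^k\mathcal H$ with the following properties.*

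1. *$\|\Omega^\pm(r)\|\le Ce^{(e_\pm+1/2)\Theta(r)}$ for $\pm r\ge0$, uniformly in $h$ and $N$.*
2. *Any solution of the same kind that is $O(e^{(e_\pm+1)\Theta(r)})$ as $r\to\pm\infty$ is a multiple of $\Omega^\pm$.*
3. *$\Omega^\pm$ is holomorphic in $h$.*
4. *For $h=0$ the solutions, denoted by $\Omega_0^\pm$, do not depend on $N$ and are strictly positive for $0\le t_1<t_2<\cdots$.*

*Proof.* *Step 1: Comparison with harmonic oscillators.* For $r<0$ put $\alpha=\ell/|\mu|$. By (4.3), $\alpha\ge c\min(\ell,1/|h|)$. Define isometries $J_r$ from $\mathcal H$ into $L^2(\mathbb R)$ and $\mathcal H$, respectively, by
$$(J_rv)(y)=\alpha^{1/8}t_+^{1/2}v(t)\Big|_{t=\ell+\alpha^{1/4}y}\quad(r<0),\qquad (J_rv)(y)=\omega^{-1}v(y/\omega)\quad(r>0).$$
The corresponding model operators are
$$\mathsf H_r=\theta d\Bigl(-\partial_y^2+\frac\mu{|\mu|}y^2\Bigr)\quad(r<0),\qquad \mathsf H_r=\theta d\Bigl(-\Delta+\frac\mu{|\mu|}y\Bigr)\quad(r>0).$$
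Fix $T>0$, and let $r'=r\pm T/\omega(r)$ for $\pm r>0$. Let $\mathsf T_r=J_rU(r,r')J_{r'}^*$ for $r<0$, and $\mathsf T_r=J_rU(r',r)^{\mathsf T}J_{r'}^*$ for $r>0$. We claim that, uniformly in $N$,
$$\|\mathsf T_r-e^{-T\mathsf H_r}\|\to0\qquad\text{as }|r|\to\infty\text{ and }h\to0.\tag{4.5}$$

It suffices to consider sequences along which $d$ and $\mu/|\mu|$ converge. Use the variable $y$ and multiply time by $\omega(r)$. By (4.3), the coefficients converge locally uniformly to those of the model. Cutting off a Schwartz solution of the model at a large fixed radius gives an approximate solution. Hence the propagators, being contractions, converge strongly.

By (4.2) and (4.4), the real part of the rescaled potential is at least $c\min(y^2,\alpha^{3/2})$ for $r<0$, and at least $cy$ for $r>0$. For bounded initial data, the energy inequality therefore bounds the solutions in $L^2(0,T;H^1_{\rm loc})$. It also makes their time-integrated mass at large $|y|$ uniformly small. By the Aubin–Lions lemma, the solutions are precompact in $L^2(0,T;L^2)$.

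If the initial data tend weakly to zero, every limit solves the model equation with zero data, and so vanishes. Since the norm decreases in time, the terminal values then tend to zero in norm. Together with strong convergence and the compactness of the model semigroup, this gives convergence in operator norm.

Using $J_{r'}$ in place of $J_r$ at the initial time changes nothing, since $J_rJ_{r'}^*$ and its adjoint tend strongly to $1$. This proves (4.5).

*Step 2: Invariant cones.* The models form a compact family of complex harmonic oscillators. Their eigenvalues are algebraically simple [11]. They equal $(2j+1)\lambda/\omega$ for $r<0$ and $(2j+2)\lambda/\omega$ for $r>0$, where $j\ge0$.

On the relevant exterior power, the first eigenvalue is thus $e_\pm\lambda/\omega$, with a spectral projection $\Pi$ of rank one. The next is $(e_\pm+2)\lambda/\omega$. With $\kappa=T\lambda/\omega$, the spectral radius formula and compactness give, uniformly,
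$$e^{e_\pm\kappa}\textstyle\bigwedge e^{-T\mathsf H_r}=\Pi+O\bigl(e^{-\frac32\operatorname{Re}\kappa}\bigr).$$

Choose $T$ large, then $r_*$ large, and then $h_0$ and $1/N_0$ small. Starting from $r_0=\pm r_*$, define a grid by $r_{j+1}=r_j'$. By (4.3) and (4.5), the operators $B_j=e^{e_\pm\kappa_j}\bigwedge\mathsf T_{r_j}$ satisfy
$$\|B_j-\Pi_j\|+\|\Pi_j-\Pi_{j+1}\|\le\eta_j:=e^{-\frac43\operatorname{Re}\kappa_j}.\tag{4.6}$$
Solutions correspond to orbits $y_j=B_jy_{j+1}$, through
$$\bigl(\textstyle\bigwedge J_{r_j}\bigr)\Omega(r_j)=e^{e_\pm(\kappa_0+\dots+\kappa_{j-1})}y_j .$$

Let $\mathcal C_j=\{y:\|(1-\Pi_j)y\|\le\|\Pi_jy\|\}$. Describe a line in this cone by its slope as a graph over the range of $\Pi_j$. Three facts follow from (4.6).

- $B_j$ maps the lines in $\mathcal C_{j+1}$ to lines of slope $O(\eta_j)$, with Lipschitz constant $O(\eta_j)$.
- On $\mathcal C_{j+1}$, it changes $\|\Pi y\|$ by a factor $1+O(\eta_j)$.
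- If $B_jy\notin\mathcal C_j$, then $\|B_jy\|\le C\eta_j\|y\|$.

By the first fact, exactly one orbit, up to scalars, lies in all the cones. It is the limit, as $j\to\infty$, of the normalized images of the range of $\Pi_j$. This orbit defines $\Omega^\pm$.

Up to a constant, $\sum\operatorname{Re}\kappa_j$ is a Riemann sum for $\Theta$ with small relative error. So the second fact gives property 1. Every other orbit lies outside $\mathcal C_j$ for all large $j$. By the third fact it grows at least like $\exp(\frac54\sum\operatorname{Re}\kappa_j)$, which gives property 2.

We take $\Omega_0^\pm(\pm r_*)$ real and of norm one, and we normalize by $(\Omega^\pm(\pm r_*),\Omega_0^\pm(\pm r_*))=1$. This is possible, with uniform bounds, because for small $h$ both lines are close to the range of $\Pi_0$.

*Step 3: Holomorphy and positivity.* Near a given $h_1$, keep the grid, the isometries, the projections and the $\kappa_j$ of $h_1$. The propagators are holomorphic contractions. By Cauchy's estimate, (4.6) holds with $2\eta_j$ in a neighborhood of $h_1$, for all $j$ at once. The orbit constructed in Step 2 is then holomorphic in $h$. By property 2, it is a multiple of the solution belonging to $h$. This proves property 3.

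For $h=0$, the range of $\Pi_j$ is spanned by a Vandermonde determinant times a positive function. Antisymmetric functions evolve with Dirichlet conditions in the open connected set
$$\{|\mathbf y_1|<\dots<|\mathbf y_p|\}\subset\mathbb R^{4p},$$
which includes points with $\mathbf y_1=0$. With the right choice of sign, the limit $\Omega_0^\pm$ is nonnegative there. It is strictly positive by the strong maximum principle. ∎

### 4.3 Exponential closeness

A subscript $N$ now refers to problem $N$.

**Lemma 4.3.** *If $N_0\le N<N'\le\infty$ and $h$ belongs to both problems, then*
$$\|\Omega_N^\pm(r)-\Omega_{N'}^\pm(r)\|\le Ce^{-cN^{3/2}},\qquad|r|\le cN .$$

*Proof.* For $|r|\le N/2$, the two generators differ by a multiplication operator that is $O(t^3)$ and supported in $t\ge N$.

For such $r$ and $t\ge N/2$ we have $q\ge Nt/8$. So (P2) applies, for a solution started at time $r_1$ and a small constant $c_1$, to the weight
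$$\phi=c_1\min\bigl(N|r-r_1|,N^{1/2}\bigr)(t-N/2)_+ .$$
After a time of order $N^{-1/2}$, we have $\phi\ge cN^{1/2}t$ on $t\ge N$. The same holds for backward solutions.

Consider Duhamel's formula over a time interval of length at least $cN^{-1/2}$. At each intermediate time, either the forward or the backward solution has run for half of that length. Therefore
$$\|U_N(r',r)-U_{N'}(r',r)\|\le Ce^{-cN^{3/2}}\qquad\text{if }|r|,|r'|\le N/2,\quad r'-r\ge cN^{-1/2}.\tag{4.7}$$

The grids, isometries and projections of the two problems coincide for $|r|\le N/2$, and (4.7) applies to each step there. The distances $\sigma_j$ between the two distinguished lines thus satisfy $\sigma_j\le\frac12\sigma_{j+1}+Ce^{-cN^{3/2}}$.

There are at least $cN^{3/2}$ steps in the range $N/4\le|r|\le N/2$. Hence $\sigma_j\le Ce^{-cN^{3/2}}$ for $|r_j|\le N/4$. In particular, the normalized solutions are this close at $\pm r_*$.

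Going outward along the lines, each step multiplies the error by at most a constant and adds a term of the same kind. The range $|r|\le c_2N$ contains $O((c_2N)^{3/2})$ steps. So the claim holds at its grid points if $c_2$ is small. By (4.7) it holds at all times in that range. ∎

### 4.4 The expansion

Put
$$u_N=e^{S}\,\iota(\Omega_N^+,\Omega_N^-),\qquad f_N(r)=d(r)\,u_N(r,0),\qquad I_N(h,s)=\int_{-\infty}^sf_N(r)\,dr .$$

For $r<0$, (4.4) gives $\operatorname{Re}\partial_rS\ge c\,\ell^2|\zeta|\ge c\,\alpha^{3/2}\omega$. Since $\alpha$ is large when $|r|$ is large and $h$ is small, the factor $e^S$ overcomes the growth allowed by Lemma 4.2. For $r>0$ we use (4.2) and $-\Delta+rt\ge2\sqrt r$. Together with (P3), this gives
$$\|u_N(r)\|+|f_N(r)|\le Ce^{-c|r|^{3/2}}.\tag{4.8}$$

For $|r|\le cN$, the functions $u_N$ and $u_{N'}$ solve the same equation near $t=0$. Lemma 4.3, (P3) and (4.8) therefore yield
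$$\|f_N-f_{N'}\|_{L^1(\mathbb R)}\le Ce^{-cN^{3/2}}.\tag{4.9}$$

For $h=0$, the integrand of (2.4) at $t=0$ is positive almost everywhere. So $I_0(s):=I_N(0,s)$ is smooth and strictly increasing. Let $F=I_0/I_0(\infty)$.

**Theorem 4.4.** *For $h_0$ small, $I_\infty(h,\infty)$ is bounded away from zero in $\Sigma$. For all $m\ge0$, $s\ge-s_0$ and $h\in\Sigma$,*
$$\Bigl|\frac{I_\infty(h,s)}{I_\infty(h,\infty)}-\sum_{j<m}h^jD_jF(s)\Bigr|\le C^{m+1}\Gamma(1+2m/3)|h|^m .$$

*Proof.* *Step 1: The remainder estimate.* By (4.8) and Schwarz's lemma, we can decrease $\varepsilon$ so that $|I_N(h,\infty)|\ge I_0(\infty)/2$ for all finite $N$. By (4.9), a similar bound holds for $N=\infty$. Lemma B.1 now applies to the quotients $I_N(h,s)/I_N(h,\infty)$. It gives the stated estimate, with coefficients that remain to be identified.

*Step 2: Growth of the coefficients.* By Lemmas 4.3 and B.1, $\Omega_\infty^\pm(r)$ has an asymptotic series $\widehat\Omega^\pm(r)$, locally uniformly in $r$. This series solves the evolution equation formally in $h$.

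For large $|r|$, take $N=\lceil r^2\rceil$ and apply Cauchy's estimate on $|h|=\varepsilon/(2N)$. On this circle $\Theta(r)=\Theta_0(r)+O(|r|^{1/2})$, where $\Theta_0\asymp|r|^{3/2}$ belongs to $h=0$. Passing from problem $N$ to the limit changes each coefficient by $O(e^{-c|r|^3})$. Hence every coefficient of $\widehat\Omega^\pm$ is
$$O\bigl(e^{(e_\pm+3/4)\Theta_0(r)}\bigr),\qquad r\to\pm\infty.\tag{4.10}$$

*Step 3: Comparison with the formal solution.* Let $v_0$ solve (4.1) for $h=0$, and let $\psi_0=e^{S_0}v_0$. Expand $e^{-S(r)}(\mathcal U\psi_0)(s_h(r))$ in powers of $h$ and eliminate the $s$-derivatives. The result has the form $\mathcal V(r)v_0$, with $\mathcal V=1+O(h)$. The coefficients of $\mathcal V$ lie in $\mathcal A$ and grow polynomially in $r$.

By Lemma 3.3, $\partial_r\mathcal V=-H\mathcal V+\mathcal VH_0$. Hence
$$\mathcal V^{\otimes(k+1)}\Omega_0^-\qquad\text{and}\qquad\bigl((\mathcal V^{-1})^{\mathsf T}\bigr)^{\otimes k}\Omega_0^+\tag{4.11}$$
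are formal solutions as well.

Let $X$ be a polynomial differential operator. Then $\|XU_0(r+1,r)\|$ grows at most polynomially in $r$, and the same is true for the transposed propagator. To see this, apply (P2) with the weight $c(r'-r)(t-2|r|-2)_+$ at time $r'$. Then apply (P3) on cylinders of radius $c(2+|r|+t)^{-1}$.

It follows that the coefficients of (4.11) also satisfy (4.10). It follows too that all derivatives of $I_0$ decay faster than any power of $|s|$.

Consider the first order in $h$ at which $\widehat\Omega^\pm$ differs from a given scalar series times (4.11). The difference at that order solves the equation for $h=0$. By (4.10) and Lemma 4.2(2), it is a multiple of $\Omega_0^\pm$. By induction, $\widehat\Omega^\pm$ equals (4.11) times a scalar series with constant term $1$.

*Step 4: Normalization.* Contract the two series and evaluate at $t=0$, which (P3) permits. With $D=\sum h^jD_j$ and some scalar series $c(h)$, Lemma 3.3 gives
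$$f_\infty(r)\sim c(h)\,\partial_r\bigl[(DI_0)(s_h(r))\bigr].$$
By (4.9) and Lemma B.1, this expansion holds in $L^1(\mathbb R)$, so we may integrate term by term. Since $s_h(s)=s$ for $s\ge-s_0$, we obtain
$$I_\infty(h,s)\sim c(h)\,DI_0(s),\qquad I_\infty(h,\infty)\sim c(h)\,I_0(\infty).$$
The quotient therefore has the series $DF$. ∎

## 5 Continuation in the dimension

We return to (2.1), with $\nu$ in the half-plane $\mathbb H=\{\operatorname{Re}\nu>k+\frac12\}$. Note that $n'\in\mathbb H$ exactly when $n>k+1/\beta$.

The estimates in this section are uniform on each closed half-plane $\operatorname{Re}\nu\ge k+\frac12+\eta$. The letter $K$ denotes a bound of the form $C|\nu|^C$, which may increase from line to line.

### 5.1 Asymptotic integration

Let $z=x+t$, and put
$$a_-=-\sum_{j\le k}\bigl(\nu-j-\tfrac12\bigr),\qquad \mathbf e^-(x)=\bigwedge_{j\le k}|x|^{-1/2}z^je^{-z^2/4},$$
$$a_+=\sum_{j<k}(j+1),\qquad \mathbf e^+(x)=\bigwedge_{j<k}x\,(xt)^je^{-xt/2}.$$
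The norms of $\mathbf e^\pm(x)$ have positive limits as $x\to\pm\infty$.

**Lemma 5.1.** *Equation (2.1) has a forward solution $\Psi_\nu^-$ in $\bigwedge^{k+1}\mathcal H$ and a backward solution $\Psi_\nu^+$ in $\bigwedge^k\mathcal H$, holomorphic in $\nu\in\mathbb H$ and real for real $\nu$, such that*
$$\Psi_\nu^\pm(x)=e^{\theta a_\pm x^2/2}|x|^{\pi_\pm(\nu)}\bigl(\mathbf e^\pm(x)+O(K/|x|)\bigr),\qquad\pm x\ge K.\tag{5.1}$$
*Here $\pi_\pm$ are real polynomials. Any forward solution that is bounded, as $x\to-\infty$, by $|e^{\theta a_-x^2/2}|$ times a power of $|x|$ is a multiple of $\Psi_\nu^-$.*

*Proof.* *Step 1: Spectral bounds.* Let $\nu_1=\operatorname{Re}\nu$, and let $\Lambda_0\ge\Lambda_1\ge\cdots$ be the eigenvalues of the real part of $\mathsf A_\nu(x)$. For $j\le k+1$ we claim that
$$\Lambda_j\le\theta|x|\bigl(\nu_1-j-\tfrac12\bigr)_++\frac K{|x|}\quad(x\le-K),\qquad\Lambda_j\le-\theta(j+1)x+\frac Kx\quad(x\ge K).\tag{5.2}$$
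The second bound follows from $z^2\ge x^2$ and the spectrum of the radial oscillator.

For the first, put $\phi=t\psi$. Then
$$-\theta^{-1}\operatorname{Re}\langle\mathsf A_\nu\psi,\psi\rangle=\int_x^\infty\bigl(|\phi'|^2+(\tfrac14z^2-\nu_1)|\phi|^2\bigr)dz,\qquad|x|\,\|\psi\|^2\ge\int_x^\infty\Bigl(1-\frac z{|x|}\Bigr)|\phi|^2dz .$$
On $\mathbb R$, the operator $-\partial_z^2+\frac14z^2-\nu_1+b(1-z/|x|)$ has the eigenvalues $j+\frac12-\nu_1+b-b^2/x^2$. The min–max principle with $b=(\nu_1-j-\frac12)_++(\nu_1+1)^2/x^2$ gives the claim.

*Step 2: Formal solutions.* In the variables $(x,z)$, equation (2.1) reads
$$\partial_x\psi=(-\theta xX_0+X_1)\psi,\qquad X_0=\partial_z^2-\tfrac14z^2+\nu,\qquad X_1=\theta zX_0+(2\theta-1)\partial_z .$$
Consider the induced operators on antisymmetric polynomials times Gaussians. There $X_0$ is diagonalizable, its eigenvalue differences are integers, and $-a_-$ is a simple eigenvalue. The operator $X_1$ reverses parity.

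The ansatz $e^{\theta a_-x^2/2}|x|^\pi\sum_m\mathbf e_mx^{-m}$ leads to
$$\theta(X_0+a_-)\mathbf e_{m+1}=X_1\mathbf e_m-(\pi-m+1)\mathbf e_{m-1}.$$
For $m=0$ this is solvable by parity. For $m=1$, solvability determines $\pi$. For $m\ge2$, it determines the $\mathbf e_0$-component of $\mathbf e_{m-1}$. All these quantities are real polynomials in $\nu$.

For $x\to+\infty$, use $y=xt$. Then
$$\theta^{-1}\mathsf A_\nu=x(\Delta_y-\tfrac14y)+x^{-1}(\nu y-\tfrac12y^2)-\tfrac14x^{-3}y^3,$$
and the same procedure applies to polynomials times $e^{-y/2}$.

*Step 3: Actual solutions.* We treat $x\to-\infty$. The other case is the same after reversing time. Remove the scalar factor in (5.1), and write the resulting equation as $y'=\mathsf My$. Truncating the formal series gives $\mathbf e=\mathbf e^-+O(K/|x|)$ with
$$\|\mathbf e'-\mathsf M\mathbf e\|\le K|x|^{-3},\qquad\|\mathbf e'\|+\|\mathsf M\mathbf e\|+\|\mathsf M^*\mathbf e\|\le K .$$
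For the bound on $\mathsf M^*\mathbf e$, note that the imaginary part of $\mathsf M$ is $\theta\operatorname{Im}\nu\sum_iz_i+O(K/|x|)$.

By (5.2) and $\nu_1>k+\frac12$, the second eigenvalue of $\operatorname{Re}\mathsf M$ is at most $-c|x|$ for $x\le-K$. Min–max on the span of $\mathbf e$ and $w$ then gives $\operatorname{Re}\langle\mathsf Mw,w\rangle\le-c|x|\|w\|^2$ for all $w\perp\mathbf e$.

Write a solution as $y=a\mathbf e+w$ with $w\perp\mathbf e$. Taking inner products with $\mathbf e$ and with $w$, we obtain
$$|a'|\le K\bigl(|x|^{-3}|a|+\|w\|\bigr),\qquad\|w\|'\le-c|x|\,\|w\|+K|x|^{-3}|a| .$$
For $x\le-K$, the cone $\|w\|\le x^{-2}|a|$ is therefore forward invariant. Inside it, $|a'/a|\le K/x^2$.

Start solutions at $x_0$ with the data $\mathbf e(x_0)$, and let $x_0\to-\infty$. By Montel's theorem, a subsequence converges weakly to a solution that is holomorphic in $\nu$ and satisfies (5.1).

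A solution that is outside the cone at some time is outside at all earlier times. It then grows at least like $e^{cx^2}$ as $x\to-\infty$. So the polynomially bounded solutions form a linear space inside the cone, which must have dimension one. This proves uniqueness, and the local constructions in $\nu$ fit together. ∎

Define
$$\psi_\nu=\iota(\Psi_\nu^+,\Psi_\nu^-),\qquad M(\nu)=\int_{-\infty}^\infty\psi_\nu(x,0)\,dx .$$
For $|x|\le K$, norms grow in the direction of evolution at a rate that is polynomially bounded in $|\nu|$. For $x\le-K$, we bound $\Psi_\nu^-$ by (5.1) and $\Psi_\nu^+$ by (5.2). This gives
$$\|\psi_\nu(x)\|\le e^K|x|^Ke^{-\theta(\nu_1-k-1/2)x^2/2}.$$
For $x\ge K$, (5.2) gives Gaussian decay. By (P3), $M$ is holomorphic in $\mathbb H$, and
$$|M(\nu)|\le e^K.\tag{5.3}$$

### 5.2 Integer dimensions and large complex dimensions

We need the Gaussian and Laguerre forms of Selberg's integral [12, Chapter 4]:
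$$Z_m=(2\pi/\theta)^{m/2}\,\theta^{-\theta m(m-1)/2}\prod_{i=1}^m\frac{\Gamma(1+i\theta)}{\Gamma(1+\theta)},$$
$$\widetilde Z_m:=\int_{(0,\infty)^m}\prod_{i<l}|y_i-y_l|^\beta\prod_iy_i^{\beta-1}e^{-\theta y_i}\,dy=\theta^{-\theta m(m+1)}\prod_{i=1}^m\frac{\Gamma(1+i\theta)\,\Gamma(\theta+i\theta)}{\Gamma(1+\theta)} .$$

**Lemma 5.2.** *For integers $n>k+1/\beta$, the function $\psi_{n'}$ is a nonzero multiple of $\psi_{n,k}$. With a real constant $c_k\ne0$ independent of $n$,*
$$M(n')=c_k\,\frac{\Gamma(n-k)}{\Gamma(n+1)}\prod_{j=0}^k\frac{Z_{n-j}}{\widetilde Z_{n-1-j}}.\tag{5.4}$$

*Proof.* Apply Laplace's method to (2.2). As $x\to-\infty$, substitute $y_i=x-x_i$ for $i\le j$, and rescale the other variables by $1/|x|$. As $x\to+\infty$, exchange the roles of the two groups. With relative error $o(1)$ in $\mathcal H$, we get
$$\psi_{n,j}\sim\widetilde Z_{n-1-j}\,|x|^{*}\,e^{-\theta(n'-j-1/2)x^2/2}\,p_j^-(z)\,e^{-z^2/4},\qquad x\to-\infty,$$
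$$\psi_{n,j}\sim Z_{n-1-j}\,x^{*}\,e^{-\theta(j+1)x^2/2}\,p_j^+(xt)\,e^{-xt/2},\qquad x\to+\infty .$$
Here $*$ stands for exponents that we do not need. The $p_j^\pm$ are real polynomials of exact degree $j$ that do not depend on $n$.

By Lemma 5.1, $\psi_{n,0}\wedge\dots\wedge\psi_{n,k}$ is a multiple of $\Psi_{n'}^-$. The powers of $|x|$ must then match. The multiplier is a nonzero constant times $\prod_{j\le k}\widetilde Z_{n-1-j}$.

Contracting this wedge product with $\Psi_{n'}^+$ gives a linear combination of the $\psi_{n,i}$. Its coefficients are, up to constant factors, the pairings $(\Psi_{n'}^+,\bigwedge_{j\ne i}\psi_{n,j})$, which do not depend on $x$.

Let $x\to+\infty$. The pairings with $i<k$ vanish. The one with $i=k$ is a nonzero constant times $\prod_{j<k}Z_{n-1-j}$. Lemma 2.1 now gives (5.4). ∎

**Lemma 5.3.** *The function $\psi_\nu(x,0)$ extends holomorphically to $\mathbb H\times\mathbb C$. For $\nu\in\mathbb H$ with $|\nu|$ large, $M(\nu)\ne0$, and with the variables (1.1),*
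$$\frac1{M(\nu)}\int_{-\infty}^x\psi_\nu(x',0)\,dx'=\frac{I_\infty(h,s)}{I_\infty(h,\infty)},\qquad s\ge-s_0.\tag{5.5}$$

*Proof.* We first continue $\Psi_\nu^\pm(x;\sigma\,\cdot)$ in the time $x$ and in the dilation $\sigma$ of all variables $t_i$. For real $x$ and $\sigma>0$, follow the path
$$x(\tau)=x_0+\tau(x-x_0),\qquad \sigma(\tau)=\sigma^\tau,\qquad 0\le\tau\le1 .$$
Along it, $\Psi_\nu^-$ evolves with the one-particle generator
$$\theta(x-x_0)\Bigl(\sigma^{-\tau}\Delta-\sigma^\tau t\bigl(\tfrac14(x(\tau)+\sigma^\tau t)^2-\nu\bigr)\Bigr)+(\log\sigma)\,t\partial_t .$$

Let $x$ range over a bounded subset of $\mathbb C$, let $|\arg\sigma|<\pi/7$, and take $x_0$ very negative. Then the coefficients of $\Delta$ and of $-t^3$ lie in the right half-plane. The last term is of lower order, since $|\langle t\partial_tv,v\rangle|\le\|\nabla v\|\|t^{1/2}v\|$. So (P1) gives the continuation.

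For $\Psi_\nu^+$, take $x_0$ large and positive and reverse the sign of the first term. The first claim follows by taking $\sigma=1$ and using (P3).

Now let $\nu$ be real and large. Put $\sigma=\nu^{-1/6}$ and $x=2\sqrt\nu+\sigma s_h(r)$. The definitions in Section 4 give
$$\Theta(r)\sim\theta x^2/4\quad(r\to\pm\infty),\qquad S(r)\sim-\theta\nu x^2/2\quad(r\to-\infty).$$
Moreover, $a_-=-(k+1)\nu+e_-/2$ and $a_+=e_+/2$. Hence (5.1) and Lemma 4.2(2) yield
$$\Psi_\nu^-(x;\sigma\,\cdot)=c^-(\nu)\,e^{(k+1)S}\,\Omega_\infty^-(r),\qquad\Psi_\nu^+(x;\sigma\,\cdot)=c^+(\nu)\,e^{-kS}\,\Omega_\infty^+(r).\tag{5.6}$$
Consequently,
$$\int_{-\infty}^{2\sqrt\nu+\sigma s}\psi_\nu(x,0)\,dx=\sigma^{2k+1}c^+c^-I_\infty(h,s),\qquad M(\nu)=\sigma^{2k+1}c^+c^-I_\infty(h,\infty).\tag{5.7}$$

As $h\to0$, $\Omega_\infty^\pm(0)$ tends to $\Omega_0^\pm(0)\ne0$. Pairing (5.6) at $r=0$ with this limit continues $c^\pm$ holomorphically to all large $\nu\in\mathbb H$. By the identity theorem, (5.7) persists there, and so does (5.6) for $r\ge0$.

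Suppose that $c^\pm(\nu)=0$. Then $\Psi_\nu^\pm(x;\sigma\,\cdot)$ vanishes for $x$ on a ray, hence for all $x$. The same is true for all positive multiples of $\sigma$, hence for $\sigma=1$ by analyticity. This contradicts (5.1). So $c^\pm(\nu)\ne0$, and the lemma follows from (5.7) and Theorem 4.4. ∎

### 5.3 Absence of poles

To reach small dimensions, we must exclude zeros of $M$ in all of $\mathbb H$. The function $M$ grows too fast for Carlson's theorem, but its logarithm does not.

**Theorem 5.4.** *The function $M$ has no zeros in $\mathbb H$. Hence*
$$E(\nu,x)=\frac1{M(\nu)}\int_{-\infty}^x\psi_\nu(x',0)\,dx'$$
*is holomorphic on $\mathbb H\times\mathbb C$, and $E(n',x)=E_{n,k}(x)$ for all integers $n>k+1/\beta$.*

*Proof.* We first interpolate the right side of (5.4). Let $g(m)$ be $\log\Gamma(1+\theta m)$ or $\log\Gamma(\theta+\theta m)$. Since $g'''(m)=O(|m|^{-2})$, the series $-\sum_{i\ge1}g'''(m+i)$ converges for $\operatorname{Re}m>-1$. Integrating it three times and adding a cubic polynomial, we get a holomorphic function $G$ of polynomial growth with
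$$G(0)=0,\qquad G(m)-G(m-1)=g(m).$$
Thus the right side of (5.4) extends to a zero-free holomorphic function $M_*$ on $\mathbb H$. It is real on the real axis, and its logarithm grows polynomially.

By Lemma 5.3, $M/M_*$ has no zeros in some half-plane $\operatorname{Re}\nu\ge\nu_2$. It is real on the real axis and equals $1$ at the points $n'$. So it has a holomorphic logarithm $\Xi$ there that vanishes at all these points. By (5.3), $\operatorname{Re}\Xi\le C|\nu|^C$.

Let $\operatorname{Re}\nu\ge\nu_2+1$. Choose a point $n'$ of order $|\nu|^2$ such that the disc about $n'$ of radius $n'-\nu_2$ contains $\nu$ at distance at least $\frac12$ from its boundary. The Borel–Carathéodory inequality on this disc bounds $|\Xi(\nu)|$ by a power of $|\nu|$.

By Carlson's theorem, a holomorphic function of polynomial growth in a right half-plane that vanishes along a real arithmetic progression is zero. Thus $\Xi=0$, and $M=M_*$ throughout $\mathbb H$. The last assertion follows from Lemmas 2.1 and 5.2. ∎

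## 6 Summation

**Theorem 6.1.** *Let $\beta>0$ and $k\ge0$. The limit law $F_k$ is smooth. Put $G_{k,j}=D_jF_k$.*

1. *For every $s_0$ there is a constant $C$ such that (1.5) holds for all $m\ge0$, $s\ge-s_0$ and $n>k+1/\beta$.*
2. *For every $s\in\mathbb R$, the series (1.3) converges for small $y>0$ and continues analytically along $(0,\infty)$. The continuation is $O(e^{\nu_1y})$ for every $\nu_1>k+\frac12$.*
3. *The identity (1.4) holds for all $s\in\mathbb R$ and all integers $n>k+1/\beta$.*

*Proof.* Fix $s\ge-s_0$, and let $g(\nu)=E(\nu,2\sqrt\nu+\nu^{-1/6}s)$. By Theorem 5.4, $g$ is holomorphic in $\mathbb H$, and $g(n')$ is the left side of (1.4).

By (5.5), $g$ continues to a sector $|\arg\nu|<\frac\pi2+\frac32\delta$, $|\nu|>\nu_0$. There it satisfies the estimate of Theorem 4.4. Letting $n\to\infty$ shows that $F=F_k$.

This proves part 1 for large $n$, along with the bound $|G_{k,j}|\le C^{j+1}\Gamma(1+2j/3)$. That bound covers the finitely many remaining $n$, after enlarging $C$.

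Let $\Gamma_1$ be the line $\operatorname{Re}\nu=\nu_1>k+\frac12$, with its far ends bent into the directions $\pm(\frac\pi2+\delta)$. The function $g$ is bounded on and to the right of $\Gamma_1$. Hence
$$B(y)=\frac1{2\pi i}\int_{\Gamma_1}e^{\nu y}g(\nu)\,\frac{d\nu}\nu$$
is analytic for $y>0$, does not depend on $\nu_1$, and is $O(e^{\nu_1y})$ as $y\to\infty$.

For small $y$, move the contour out to the radius $m/y$ and insert the estimate of Theorem 4.4. By Hankel's formula, the first $m$ terms give the first $m$ terms of (1.3). The remainder is at most
$$C^{m+1}\Gamma(1+2m/3)\,(y/m)^{2m/3}\le C\,(Cy^{2/3})^m .$$
This proves part 2, with $B=B_k(s;\cdot)$.

Finally, Fubini's theorem and Cauchy's formula give
$$\nu\int_0^\infty e^{-\nu y}B(y)\,dy=g(\nu),\qquad\operatorname{Re}\nu>\nu_1 .$$
Taking $k+\frac12<\nu_1<\nu=n'$ proves part 3. ∎

## A Facts on parabolic equations

We consider radial solutions of $\partial_rv=a(r)\Delta v-V(r,t)v$ on $\mathbb R^4$, over a compact time interval, with continuous coefficients. We assume that $a$ and $V+C$ take values in a sector $|\arg(\cdot)|\le\pi/2-c$, that $|a|\asymp1$, and that $|V+C|$ is comparable to a power of $1+t$.

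**(P1)** By Lions' theorem [19, Chapter 3], the equation has a propagator on $\mathcal H$. The propagator depends holomorphically on parameters on which the coefficients depend holomorphically. Terms of relative form bound zero may be added. Every distributional solution that is locally bounded in $\mathcal H$ is given by the propagator, as the energy identity with a spatial cut-off shows.

**(P2)** Suppose that $\operatorname{Re}\langle(-a\Delta+V)v,v\rangle\ge c(\|\nabla v\|^2+\langle qv,v\rangle)$ with $q\ge0$. Let $\phi(r,t)\ge0$ be locally Lipschitz, with $t\phi_t^2+|\phi_r|\le c'q$ and $c'$ small. Then $\|e^\phi v\|$ does not increase in time. This is the energy identity for the bounded weights $\min(\phi,L)$, followed by $L\to\infty$.

**(P3)** Suppose that $|V|\le\varrho^{-2}$ on a parabolic cylinder of radius $\varrho\le1$ in $\mathbb R\times\mathbb R^4$. Then $|v|\le C\varrho^{-2}\sup_r\|v(r)\|$ at the center of its top face, where the supremum is over the times of the cylinder. If also $|\nabla^jV|\le C_j\varrho^{-2-j}$, each spatial derivative of $v$ costs a further factor $C\varrho^{-1}$. These are the rescaled interior estimates for parabolic equations [10].

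The same statements hold for the transposed equation and for tensor powers.

## B From exponential closeness to Gevrey bounds

**Lemma B.1.** *For integers $N\ge N_0$, let $g_N$ be holomorphic in $|h|<\varepsilon/N$, and let $g_\infty$ be defined in $\Sigma$. Suppose that these functions take values in a Banach space, are uniformly bounded, and satisfy*
$$\|g_N-g_{N'}\|\le Ce^{-cN^{3/2}},\qquad N<N'\le\infty,$$
*wherever both are defined. Then the $j$-th Taylor coefficient of $g_N$ converges to a limit $\hat g_j$, with error $O_j(e^{-cN^{3/2}/2})$. For small $h\in\Sigma$ and all $m\ge0$,*
$$\Bigl\|g_\infty(h)-\sum_{j<m}\hat g_jh^j\Bigr\|\le C^{m+1}\Gamma(1+2m/3)|h|^m .$$

*Proof.* Put $\delta_N=g_N-g_{N-1}$, with $g_{N_0-1}=0$. By Cauchy's estimate, the $j$-th Taylor coefficient of $\delta_N$ is at most $Ce^{-c(N-1)^{3/2}}(N/\varepsilon)^j$. This gives the first assertion.

Given $h$, let $N_1=\lfloor\varepsilon/(2|h|)\rfloor$. The remainder is made up of three kinds of terms:

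- the Taylor remainders of order $m$ of the $\delta_N$ with $N\le N_1$;
- the Taylor polynomials of degree less than $m$ of the $\delta_N$ with $N>N_1$;
- the difference $g_\infty-g_{N_1}$, for which we put $N=N_1$.

Each of them is at most $Ce^{-cN^{3/2}/2}(4N|h|/\varepsilon)^m$. Finally,
$$\sum_NN^me^{-cN^{3/2}/2}\le C^{m+1}\Gamma(1+2m/3).\qquad∎$$
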